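\documentclass[10pt]{amsart}

\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Additive twists over function fields]{Square-root cancellation in additive twists \\ over function fields of large characteristic}
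\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove square-root cancellation, uniformly in the frequency, for additive twists of the coefficients of tame, geometrically irreducible cusp forms on ${\rm GL}_n$ over $\Fq(t)$, for every $n \geq 2$, and for additive twists of the M\"obius function. The characteristic is assumed to exceed the degree of the polynomials in the sum.
\end{abstract}

\maketitle

\section*{Introduction}

Additive twists measure how strongly the coefficients of an $L$-function can correlate with a linear phase. Let $q$ be a power of a prime $p$, and let $\psi$ be a non-trivial additive character of $\Fq$. The data are:
\begin{enumerate}
   \item a unitary cuspidal automorphic representation $\pi$ of ${\rm GL}_n$ over $\Fq(t)$, $n \geq 2$, whose standard $L$-function has coefficients $\lambda_\pi(m)$;
   \item a frequency $\alpha \in \Fq(\!(1/t)\!)$, and the character $e$ of this field obtained by applying $\psi$ to the coefficient of $1/t$;
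   \item the set $\cM_d(\Fq)$ of monic polynomials of degree $d$, which has $X = q^d$ elements.
\end{enumerate}
The conjecture that concerns us asserts that, uniformly in $\alpha$,
\begin{equation*}
   \sum_{m \in \cM_d(\Fq)} \lambda_\pi(m) \, e(\alpha m) \ll X^{1/2+\varepsilon}.
\end{equation*}
The same estimate is expected for the M\"obius function $\mu$. Parseval's identity shows that no smaller exponent is possible.

Over $\mathbb{Q}$, the case $n=2$ goes back to Wilton \cite{Wi1929}. Miller \cite{Mi2006} discusses the conjecture for general $n$ and obtains the exponent $3/4$ for $n=3$. For $\mu$, Baker and Harman \cite{BaHa1991} obtain $3/4$ under the generalized Riemann Hypothesis. Over $\Fq[t]$ the Riemann Hypothesis is a theorem, and it again leads to $3/4$: see Hayes \cite{Ha1966} for primes, and Bienvenu--L\^e \cite{BiLe2019} and Porritt \cite{Po2018} for $\mu$. To our knowledge, no smaller exponent valid for all $\alpha$ was available for $\mu$ or for $n \geq 3$, even as $q \to \infty$.

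The closest earlier work is that of Sawin. He uses vanishing theorems in \'etale cohomology to approach square-root cancellation in short intervals \cite{Sa1} and in progressions to squarefree moduli \cite{Sa3}. In \cite{Sa2} he treats additive twists on ${\rm GL}_2$ through hyperplane sections of symmetric power sheaves, and determines the characteristic cycles of these sheaves in any rank. We use this geometric formulation.

Our main result, Theorem~\ref{main}, applies when the Galois representation of $\pi$ is tamely ramified and geometrically irreducible. If $c$ is the degree of the conductor and $p > d$, it gives
\begin{equation*}
   \Big| \sum_{m \in \cM_d(\Fq)} \lambda_\pi(m) \, e(\alpha m) \Big| \leq C^{d+c} \, q^{(d+3)/2},
\end{equation*}
with $C$ depending only on $n$. The same bound holds for $\mu$, and for the coefficients of $1/L(s,\pi)$ and of the logarithmic derivative. Since $q > d$, the right hand side is $X^{1/2}(Xq^c)^{o(1)}$ as $d \to \infty$. Thus the conjectured exponent holds throughout the range $p > d$, in which $q$ may be of the same size as $d$.

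We do not prove the conjecture for fixed $q$ and $d \to \infty$. The hypothesis $p>d$ enters in Lemma~\ref{rigid}, Proposition~\ref{local} and Lemma~\ref{euler}, and the first of these is false without it.

The sum is controlled by the cohomology of a sheaf on a hyperplane in the space of divisors of degree $d$ on $\mathbb{P}^1$. The classical principle of Hooley and Katz \cite{Ho1991} bounds the number of non-zero cohomology groups in terms of the dimension of a singular locus. Here that dimension can be a positive proportion of $d$. In Section~\ref{sec:denominators} we show that the locus nevertheless lies in finitely many disjoint linear spaces, each consisting of the multiples of one divisor.

Section~\ref{sec:local} is purely local. A change of coordinate on the curve removes all dependence on the quotient by that divisor, apart from multiplicative characters. Each linear space therefore behaves like a coefficient of a character twist of the $L$-function, and its dimension costs nothing. This yields the vanishing theorem of Section~\ref{sec:global}. Betti numbers are estimated in Section~\ref{sec:betti}.

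The main theorem is stated and proved in Section~\ref{sec:main}. It implies that $\mu$ has cancellation on every affine subspace of dimension at least $(1/2+\varepsilon)d$ once $d$ is large, and this threshold is sharp. In \S~\ref{ss:primes} we lower Hayes' exponent for exponential sums over primes from $3/4$ to $2/3$. Both applications assume $p>d$.

\section{Denominators of a linear form}\label{sec:denominators}

Until Section~\ref{sec:main} we work over an algebraic closure $k$ of $\Fq$, and we assume $p > d \geq 1$.

\subsection{Notation}
Let $V_d = H^0(\mathbb{P}^1,\mathcal{O}(d))$, identified with the polynomials in $t$ of degree at most $d$. The projective space $P_d$ of lines in $V_d$ parametrizes effective divisors of degree $d$. The divisors avoiding $\infty$ form the affine space $\cM_d$ of monic polynomials. We let
\[ \Pi : (\mathbb{P}^1)^d \rightarrow P_d \]
be the quotient by the symmetric group $S_d$. For effective divisors $E$ and $E'$, we write $E \wedge E'$ and $E \vee E'$ for their minimum and maximum.

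Fix a finite set $N \subset \mathbb{P}^1(k)$ containing $\infty$. Fix also a non-zero linear form $\xi$ on $V_d$, and let $H \subset P_d$ be the hyperplane that it defines.

\begin{definition}
An effective divisor $E$ of degree at most $d$ \emph{kills} $\xi$ if $\xi$ vanishes on the space $I_E \subset V_d$ of sections vanishing along $E$. A minimal divisor $G$ with this property is a \emph{denominator} of $\xi$. It is \emph{short} if
\[ \deg G + \#(\supp G - N) \leq d. \]
\end{definition}

A divisor of degree $d$ kills $\xi$ exactly when it lies in $H$. For a denominator $G$, let
\[ P_G = \{ D \in P_d \mid D \geq G \}, \]
a linear subspace of $H$. The following is part of the classical apolarity theory of binary forms.

\begin{lemma}\label{gcd}
If $E$ and $E'$ kill $\xi$ and $\deg(E \vee E') \leq d+1$, then $E \wedge E'$ kills $\xi$. Consequently, every point of $H$ lies in exactly one $P_G$.
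\end{lemma}
\begin{proof}
We have $I_E \cap I_{E'} = I_{E \vee E'}$. Each of these three spaces has codimension equal to the degree of its divisor. Hence $I_E + I_{E'}$ has codimension $\deg(E \wedge E')$, and it equals $I_{E \wedge E'}$. For the last assertion, apply this to two denominators that are both at most $D \in H$.
\end{proof}

\subsection{Rigidity}
Denominators of degree larger than $d/2$ usually move in families of large dimension. The short ones do not.

\begin{lemma}\label{rigid}
The form $\xi$ has only finitely many short denominators.
\end{lemma}
\begin{proof}
Write a short denominator as $G = G_N + \sum_{i=1}^r \kappa_i x_i$, with $G_N$ supported on $N$, the $x_i \notin N$ distinct, and $\kappa_i \geq 1$. There are finitely many possibilities for $G_N$, $r$ and the $\kappa_i$, so we fix them. Let $\gamma = \deg G$; then $\gamma + r \leq d$. Choose a section $g_N$ with divisor $G_N$ and put
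\[ g = g_N \prod_{i=1}^r (t-x_i)^{\kappa_i} \in V_\gamma. \]
The condition $\xi(gV_{d-\gamma}) = 0$ defines a closed subscheme of the space of tuples $(x_i)$. It is enough to show that its tangent space vanishes at each point where $G$ is a denominator.

Suppose that $(\dot{x}_i)$ is a non-zero tangent vector at such a point. Then
\[ \dot{g} = -\sum_i \kappa_i \dot{x}_i \frac{g}{t-x_i} \in V_\gamma \]
satisfies $\xi(\dot{g}V_{d-\gamma}) = 0$. Choose $i$ with $\dot{x}_i \neq 0$. Since $0 < \kappa_i < p$, the section $\dot{g}$ vanishes to order exactly $\kappa_i - 1$ at $x_i$. In particular $\dot g \neq 0$, and $G' = \dv \dot{g}$ kills $\xi$. Now $G'$ has degree $\gamma$ and $G' \geq G - \sum_l x_l$, so that
\[ \deg(G \vee G') \leq \gamma + r \leq d. \]
By Lemma~\ref{gcd}, $G \wedge G'$ kills $\xi$. It is strictly smaller than $G$ at $x_i$, a contradiction.
\end{proof}

We let $\Sigma \subset H$ be the union of the $P_G$ over all short denominators. By the two lemmas, it is a finite disjoint union of linear spaces.

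\begin{remark}\label{smallp}
Lemma~\ref{rigid} fails for $d = 2p-2$, $p \geq 3$. Let $\xi$ be the coefficient of $t^{p-1}$. The pairing $\xi(ab)$ on $V_{p-1}$ is non-degenerate, so no divisor of degree less than $p$ kills $\xi$. Hence the divisor of $(t-x)^p = t^p - x^p$ is a short denominator for every $x \in k$.
\end{remark}

\subsection{The singular locus}
Let $Y = \Pi^{-1}(H)$. If $l_z \in V_1$ denotes a local choice of section vanishing at $z$, then $Y$ is defined by
\begin{equation}\label{Phi}
   \Phi(z_1,\ldots,z_d) = \xi(l_{z_1} \cdots l_{z_d}) = 0.
\end{equation}
The next lemma is an elementary form of the singular support computation in \S~2 of \cite{Sa2}.

\begin{lemma}\label{smooth}
If $z \in Y$ and $\Pi(z) \notin \Sigma$, then there is an index $i$ with $z_i \notin N$ and $\partial \Phi / \partial z_i \neq 0$ at $z$.
\end{lemma}
\begin{proof}
Let $D = \Pi(z)$, and let $G$ be the denominator with $G \leq D$. Suppose that no such index exists. For each $i$ with $z_i \notin N$, the restriction of $\Phi$ to the $i$-th coordinate line through $z$ is a section of $\mathcal{O}(1)$ with a double zero. It is therefore zero, which means that $D - z_i$ kills $\xi$. By the uniqueness in Lemma~\ref{gcd}, we get $G \leq D - z_i$. Thus $D$ exceeds $G$ at every point of $\supp G - N$. Hence $G$ is short and $D \in \Sigma$.
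\end{proof}

\section{The local structure along a denominator}\label{sec:local}

Sheaves have coefficients in $\Ql$, $\ell \neq p$, and Tate twists are omitted. For perverse sheaves we refer to \cite{BBD}. We often use Artin's theorem: if $Q$ is perverse on an affine variety, then $H^i(Q) = 0$ for $i>0$ and $H^i_c(Q) = 0$ for $i<0$.

\subsection{Symmetric power sheaves}\label{ss:sheaves}
Let $F$ be an irreducible lisse sheaf of rank $n \geq 1$ on $\mathbb{P}^1 - N$, whose local monodromy at each point of $N$ is tame and quasi-unipotent. Let $\cF$ be the sheaf on $\mathbb{P}^1$ obtained by middle extension to $\mathbb{A}^1$, followed by extension by zero at $\infty$. Put
\[ c = \sum_{x \in \mathbb{A}^1(k)} c_x, \qquad c_x = n - \dim \cF_x. \]
For a representation $\sigma$ of $S_d$, let
\[ \cF_\sigma = (\Pi_* \cF^{\boxtimes d} \otimes \sigma)^{S_d}. \]
For trivial $\sigma$ this is the sheaf used by Drinfeld \cite{Dr1983} and Laumon \cite{La1987}. We use the same notation for sheaves on an open curve $U$ and its symmetric powers $U^{(e)}$.

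The map $\Pi$ is finite and $\cF[1]$ is perverse, so $\cF_\sigma[d]$ is perverse. It vanishes outside $\cM_d$. On $\cM_d$ it is the intermediate extension of a semisimple local system, because finite direct images and direct summands preserve this property.

We fix $h$ with $0 \leq h \leq d$ and take
\begin{equation}\label{sigma}
   \sigma = {\rm Ind}_{S_h \times S_{d-h}}^{S_d} (1 \boxtimes {\rm sgn}), \qquad \cK = \cF_\sigma.
\end{equation}
\emph{If $n=1$ we require $h=0$}, so that $\sigma = {\rm sgn}$.

\begin{definition}
A bounded constructible complex on a variety $Z$ is \emph{good} if every simple constituent $Q$ of its perverse cohomology sheaves satisfies $H^i_c(Z,Q) = 0$ for $i > 1$.
\end{definition}

Good complexes are stable under shifts, cones and direct summands. A good complex in perverse degrees at most $a$ has $H_c^i = 0$ for $i > a+1$.

\begin{lemma}\label{kunneth}
We have $H^i(P_d,\cK) = 0$ for $i > d+1$. Furthermore, let $U \subset \mathbb{P}^1 - N$ be a non-empty open set, let $\cL$ be lisse of rank one on $U$, let $e \leq d$, and let $\tau = \sigma|_{S_e}$. Then $(F \otimes \cL)_\tau$ is good on $U^{(e)}$.
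\end{lemma}
\begin{proof}
The K\"unneth formula gives
\[ H_c^*(U^{(e)},(F \otimes \cL)_\tau) = \big( H_c^*(U,F \otimes \cL)^{\otimes e} \otimes \tau \big)^{S_e}, \]
with the usual rule of signs. Here $H_c^0(U,F \otimes \cL) = 0$. If $n \geq 2$, irreducibility gives $H^2_c(U,F \otimes \cL) = 0$, so only degree $e$ occurs. If $n=1$, then $H_c^2$ has dimension at most one and $\tau = {\rm sgn}$. An alternating tensor involves this even line at most once, so only degrees $e$ and $e+1$ occur.

The perverse sheaf $(F \otimes \cL)_\tau[e]$ is semisimple, hence its constituents inherit this vanishing. The first assertion follows from the same computation with $H^*(\mathbb{P}^1,\cF)$.
\end{proof}

\subsection{A normal form}
Let $\iota : H \rightarrow P_d$ be the inclusion, and let $j$ be the inclusion of the complement. Let $G = \sum \kappa_x x$ be a denominator and put
\[ S = N \cup \supp G, \qquad U = \mathbb{P}^1 - S. \]
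The space $P_G$ is the disjoint union of finitely many locally closed strata
\begin{equation}\label{strata}
   Z_M = M + U^{(e)}, \qquad e = d - \deg M,
\end{equation}
where $M = \sum \mu_x x \geq G$ is supported on $S$ and has degree at most $d$. As $\infty \in S$, we view a point of $U^{(e)}$ as a monic polynomial $w$ of degree $e$. We set $w(\infty) = 1$, so that $w(x)$ is an invertible function on $U^{(e)}$ for each $x \in S$.

\begin{proposition}\label{local}
The restrictions of $\iota^* \cK$ and $\iota^! \cK$ to $Z_M$ are good.
\end{proposition}
\begin{proof}
In view of the triangle $\iota^! \cK \rightarrow \iota^* \cK \rightarrow \iota^* Rj_* j^* \cK$, it is enough to treat $\cK$ and $Rj_*j^*\cK$.

\emph{Separating the roots.} Let $b = \deg M$. The addition map $P_b \times U^{(e)} \rightarrow P_d$ is \'etale near $\{M\} \times U^{(e)}$. There the pullback of $\cK$ is a direct summand of $(\Pi_* \cF^{\boxtimes b}) \boxtimes F_\tau$, with $\tau = \sigma|_{S_e}$. By Lemma~\ref{kunneth}, $\cK|_{Z_M}$ is good.

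Finite direct images commute with $Rj_*$ and with base change. We may therefore order the $b$ roots near $M$, and treat each of the finitely many points of $(\mathbb{P}^1)^b$ above $M$ separately. At $x \in S$ use the local coordinate $t-x$, or $1/t$ if $x = \infty$; we call it $v$. Let $z_{x,1}, \ldots, z_{x,\mu_x}$ be the coordinates of the roots near $x$. We are now working near $z=0$ in $\mathbb{A}^b \times U^{(e)}$.

Since $G$ kills $\xi$, the value $\xi(m)$ depends only on the restriction of $m$ to $G$. After trivializing $\mathcal{O}(1)$ near each $x$, we can write
\[ \xi(m) = \sum_{x \in \supp G} \Res_{v=0} \, a_x(v) \, m(v) \frac{dv}{v^{\kappa_x}}. \]
Here $a_x(0) \neq 0$, for otherwise $G - x$ would kill $\xi$. The equation of $H$ becomes
\begin{equation}\label{Philocal}
   \Phi(z,w) = \sum_{x \in \supp G} \Res_{v=0} \, u_x(v;z,w) \prod_{i=1}^{\mu_x} (v - z_{x,i}) \frac{dv}{v^{\kappa_x}},
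\end{equation}
where $u_x$ is the product of $a_x$, of $w$, and of the linear factors attached to the other points of $S$. In particular
\begin{equation}\label{leading}
   u_x(0;0,w) = \beta_x \, w(x), \qquad \beta_x \in k^\times.
\end{equation}
For a sheaf $\cB$ in the variables $z$, let $\cE(\cB)$ be the restriction to $z=0$ of $Rj_*j^*(\cB \boxtimes F_\tau)$, where $j$ now denotes the inclusion of $\{\Phi \neq 0\}$. We must show that $\cE(\cF^{\boxtimes b})$ is good.

\emph{Reduction to Kummer sheaves.} The functor $\cE$ takes short exact sequences to triangles, and depends only on the restriction of $\cB$ to the strict henselization at $0$. By tameness, the restriction of $\cF$ to the strict henselization at $x$ is an iterated extension of skyscraper sheaves and of Kummer sheaves extended by zero. Hence we may assume that $\cB$ is an external product of such sheaves. We only use the following consequence: multiplying the coordinates $z_{x,i}$ by invertible functions changes $\cB$ by tensoring it with Kummer sheaves in those functions.

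\emph{The change of coordinate.} We use the classical normal form of a differential at a zero, with parameters. For $x \in \supp G$, introduce new variables $\theta_{x,1}, \ldots, \theta_{x,\kappa_x}$, with $\theta_{x,1}$ invertible, and set
\[ \varphi_x(s) = \theta_{x,1} s + \cdots + \theta_{x,\kappa_x} s^{\kappa_x}. \]
For the other $x \in S$, let $\varphi_x(s) = s$. Substitute $v = \varphi_x(s)$ and $z_{x,i} = \varphi_x(y_{x,i})$ in \eqref{Philocal}. By the invariance of residues, the term of index $x$ becomes
\[ \Res_{s=0} \, \tilde{u}_x(s) \prod_{i=1}^{\mu_x} (s - y_{x,i}) \frac{ds}{s^{\kappa_x}}, \]
where
\[ \tilde{u}_x(s) = u_x(\varphi_x(s);z,w) \, \varphi_x'(s) \Big( \frac{s}{\varphi_x(s)} \Big)^{\kappa_x} \prod_{i=1}^{\mu_x} \frac{\varphi_x(s) - \varphi_x(y_{x,i})}{s - y_{x,i}}. \]
Let $W$ be the scheme of triples $(\theta,y,w)$ satisfying
\begin{equation}\label{W}
   \tilde{u}_x(s) \equiv 1 \bmod s^{\kappa_x}, \qquad x \in \supp G.
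\end{equation}
There are as many equations as there are variables $\theta$. Let $W_0 \subset W$ be the locus $y=0$.

Put $\nu_x = \mu_x - \kappa_x \geq 0$. At $y=0$ we have $z=0$, and
\[ \tilde{u}_x(s) = u_x(\varphi_x(s);0,w) \, \varphi_x'(s) \, (\varphi_x(s)/s)^{\nu_x}, \]
which involves no $\theta_{x'}$ with $x' \neq x$. By \eqref{leading}, the constant term of \eqref{W} reads
\begin{equation}\label{kummer}
   \beta_x \, w(x) \, \theta_{x,1}^{\nu_x+1} = 1.
\end{equation}
For $2 \leq i \leq \kappa_x$, the coefficient of $s^{i-1}$ in $\tilde u_x$ is
\[ (\nu_x + i) \, \beta_x \, w(x) \, \theta_{x,1}^{\nu_x} \, \theta_{x,i} + (\text{a function of } w, \theta_{x,1}, \ldots, \theta_{x,i-1}). \]
For $1 \leq i \leq \kappa_x$ we have $1 \leq \nu_x + i \leq \mu_x \leq d < p$. The system is therefore triangular, with invertible Jacobian with respect to $\theta$. The $\theta_{x,i}$ with $i \geq 2$ are uniquely determined, and the projection $r : W_0 \rightarrow U^{(e)}$ is the finite \'etale Kummer cover \eqref{kummer}.

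\emph{Comparison.} Consider the two maps from $W$ to $\mathbb{A}^b \times U^{(e)}$ given by
\[ f_1(\theta,y,w) = (y,w), \qquad f_2(\theta,y,w) = (z,w). \]
The Jacobian computation shows that $f_1$ is \'etale along $W_0$. So is $f_2$, because near $W_0$ each $z_{x,i}$ is $y_{x,i}$ times an invertible function. Both maps restrict to $r$ on $W_0$. By \eqref{W}, we have $f_2^* \Phi = f_1^* \Phi_0$, where
\[ \Phi_0(y) = \sum_{x \in \supp G} \Res_{s=0} \prod_{i=1}^{\mu_x} (s - y_{x,i}) \frac{ds}{s^{\kappa_x}} \]
does not depend on $w$. Moreover, near $W_0$,
\[ f_2^*(\cB \boxtimes F_\tau) \cong f_1^*(\cB \boxtimes F_\tau) \otimes \cN, \]
where $\cN$ is lisse of rank one. Its restriction $\cN_0$ to $W_0$ is a tensor product of Kummer sheaves in the $\theta_{x,1}$.

Let $j_0$ be the inclusion of $\{\Phi_0 \neq 0\}$ in $\mathbb{A}^b$, and let $E$ be the stalk at $0$ of $Rj_{0*}j_0^*\cB$, a complex of vector spaces. \'Etale base change and the K\"unneth formula for direct images give
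\[ r^* \cE(\cB) \cong E \otimes r^*F_\tau \otimes \cN_0. \]
Hence $\cE(\cB)$ is a direct summand of $E \otimes F_\tau \otimes r_*\cN_0$.

By \eqref{kummer}, $r$ is pulled back from an isogeny of tori of degree prime to $p$. It follows that $r_*\cN_0$ is a direct sum of sheaves $\bigotimes_x \cL_{\chi_x}(w(x))$, with $\cL_{\chi_x}$ Kummer. For $x \neq \infty$, $w(x)$ is the product of $x-t$ over the roots $t$ of $w$. Consequently
\[ F_\tau \otimes \bigotimes_x \cL_{\chi_x}(w(x)) \cong (F \otimes \cL)_\tau, \qquad \cL = \bigotimes_{x \neq \infty} \cL_{\chi_x}(x-t). \]
This sheaf is good by Lemma~\ref{kunneth}, hence so is $\cE(\cB)$.
\end{proof}

\section{A global vanishing theorem}\label{sec:global}

We now assemble the local results. The middle degree for $H$ is $d-1$, and the following theorem holds for every hyperplane.

\begin{theorem}\label{vanishing}
Let $p>d$ and let $\cK$ be as in \S~\ref{ss:sheaves}. For every hyperplane $H \subset P_d$,
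\[ H^i(H,\cK) = 0 \quad \text{for } i > d+1. \]
\end{theorem}
\begin{proof}
Let $\iota_Y$ be the inclusion of the Cartier divisor $Y$ in $(\mathbb{P}^1)^d$. Its cycle class defines a Gysin morphism
\[ \iota_Y^* \cF^{\boxtimes d}[-2] \longrightarrow \iota_Y^! \cF^{\boxtimes d}, \]
compatible with the action of $S_d$. Let $z \in Y$ with $\Pi(z) \notin \Sigma$, and take $i$ as in Lemma~\ref{smooth}. The function $\Phi$ and the $z_l$, $l \neq i$, are \'etale coordinates at $z$. As $\cF$ is lisse at $z_i$, the sheaf $\cF^{\boxtimes d}$ is locally a lisse sheaf tensored with a pullback from the coordinates $z_l$, $l \neq i$. By relative purity, the Gysin morphism is an isomorphism at $z$.

Put $K = \cK[d]$. Apply $\Pi_*$, tensor with $\sigma$ and take invariants. Completing the resulting morphism to a triangle, we obtain
\begin{equation}\label{triangle}
   \iota^* K[-2] \longrightarrow \iota^! K \longrightarrow \mathcal{C},
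\end{equation}
with $\mathcal{C}$ supported on $\Sigma$.

The complex $\iota^*K$ lies in perverse degrees at most $0$. Since $j$ is affine, $Rj_*j^*K$ is perverse, so $\iota^!K$ lies in perverse degrees at most $1$. Hence $\mathcal{C}$ lies in perverse degrees at most $1$, and so does its restriction to any locally closed subset.

By Lemma~\ref{rigid}, $\Sigma$ is a finite disjoint union of strata \eqref{strata}. On each of them $\mathcal{C}$ is good, by Proposition~\ref{local}. Thus $H_c^i(Z_M,\mathcal{C}) = 0$ for $i>2$, and excision gives
\begin{equation}\label{Cvanish}
   H^i(H,\mathcal{C}) = 0 \quad \text{for } i > 2.
\end{equation}
Next, consider the exact sequence
\[ H^{i-1}(P_d - H,K) \rightarrow H^i(H,\iota^!K) \rightarrow H^i(P_d,K). \]
For $i>1$ the outer terms vanish, by Artin's theorem and Lemma~\ref{kunneth}. Hence so does the middle term. Together with \eqref{triangle} and \eqref{Cvanish}, this gives $H^{i-2}(H,K) = 0$ for $i > 3$, which is the assertion.
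\end{proof}

\section{Betti numbers}\label{sec:betti}

Since $q$ may be as small as $d+1$, we need a bound for Betti numbers that is exponential in $d$; a factor $d!$ would be too large. We follow the method of Katz \cite{Ka2001}, which reduces the problem to Euler characteristics. From now on, $C$ denotes an effective constant depending only on $n$, which may change from line to line.

\subsection{Euler characteristics}
We use two known results.
\begin{itemize}
   \item[(a)] (Deligne, see \S~2 of \cite{Il1981}.) Let $\mathcal{G}$ be lisse on a connected normal variety $Z$. Suppose that $Z$ has a normal compactification such that the $p$-Sylow subgroups of the inertia groups at all boundary points act trivially on $\mathcal{G}$. Then $\chi_c(Z,\mathcal{G}) = {\rm rank}(\mathcal{G}) \, \chi_c(Z)$.
   \item[(b)] (Bombieri \cite{Bo1978}, see \cite{Ka2001}.) If $Z \subset \mathbb{A}^a$ is defined by $a'$ equations of degree at most $\delta$, then $|\chi_c(Z)| \leq (4\delta+9)^{a+a'}$.
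\end{itemize}

\begin{lemma}\label{euler}
For every affine subspace $Z \subset \cM_d$, we have $|\chi_c(Z,\cK)| \leq C^{d+c}$.
\end{lemma}
\begin{proof}
Let $T \rightarrow \mathbb{P}^1$ be the Galois cover, with group $\Gamma$, cut out by the reduction of a lattice in $F$ modulo the maximal ideal. It is tamely ramified, and the pullback of $F$ has pro-$\ell$ monodromy. The space $P_d$ is the quotient of the projective variety $T^d$ by $\Gamma \wr S_d$. As $p>d$, every point stabilizer has order prime to $p$.

Partition $Z$ into finitely many smooth connected pieces on which the multiplicities of the roots, and the multiplicities at the points of $N$, are constant. On each piece $\cK$ is lisse, and (a) applies with the normalization of its closure in $P_d$. Therefore
\begin{equation}\label{integral}
   \chi_c(Z,\cK) = \int_Z \dim \cK_m \, d\chi_c.
\end{equation}

The function $\dim \cK_m$ is the Dirichlet convolution, in degrees $h$ and $d-h$, of two multiplicative functions on monic polynomials over $k$. They give the dimensions of the symmetric and exterior powers of the stalks of $\cF$. Their generating series at a point $x$ are
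\[ (1-u)^{-n} (1-u)^{c_x} \quad \text{and} \quad (1+u)^n (1+u)^{-c_x}. \]
The factors involving $c_x$ give two functions supported on polynomials with all roots in $N$. For each of them, the sum of the absolute values in degrees at most $d$ is at most $2^{c+d}$. A factor $(1-u)^{-1}$ gives the constant function $1$. A factor $1+u$ gives the indicator function of squarefree polynomials. The identity
\[ 1 + u = (1-u)^{-1} \prod_{i \geq 1} \big(1+u^{2^i}\big)^{-1} \]
shows that the latter counts the factorizations $a_0 a_1^2 a_2^4 \cdots$ of its argument into monic polynomials, with the sign $(-1)^{\deg a_1 + \deg a_2 + \cdots}$.

Fix the factors with roots in $N$ and the degrees of all the other factors. We obtain
\[ \dim \cK_m = \sum_R n_R \, \# R_m, \qquad \sum_R |n_R| \leq C^{d+c}, \]
where each $R$ is a variety of factorizations, finite over $Z$, with fibres $R_m$. On the pieces above, the monodromy of these fibres comes from permuting the roots of $m$, so it has order prime to $p$. After refining the partition, (a) gives $\int_Z \#R_m \, d\chi_c = \chi_c(R)$.

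Finally, introduce as further unknowns the polynomials $b_i = a_i b_{i+1}^2$, whose degrees are at most $d/2^i$, and the partial products of the $2n$ main factors. Then $R$ is defined by $O_n(d)$ equations of degree at most $3$ in $O_n(d)$ variables. By (b), $|\chi_c(R)| \leq C^d$, and the lemma follows from \eqref{integral}.
\end{proof}

\subsection{Hyperplane sections}
Let $B(Z) = \sum_i \dim H^i_c(Z,\cK)$.

\begin{proposition}\label{betti}
If $Z$ is $\cM_d$ or an affine hyperplane in $\cM_d$, then $B(Z) \leq C^{d+c}$.
\end{proposition}
\begin{proof}
On $\cM_d$ the perverse sheaf $\cK[d]$ is an intermediate extension, so it has no quotient supported on a hyperplane. Hence $Q = \cK|_Z[\dim Z]$ is perverse in both cases.

We use the dual form of Deligne's weak Lefschetz theorem, see the appendix to \cite{Ka1993}. If $Q$ is perverse on an affine space $Z$ and $Z'$ is a general affine hyperplane, then $Q' = Q|_{Z'}[-1]$ is perverse and
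\[ \dim H_c^i(Z,Q) \leq \dim H_c^{i-1}(Z',Q') \quad \text{for } i \geq 1. \]
The groups with $i<0$ vanish by Artin's theorem. The dimension of $H^0_c(Z,Q)$ is then determined by the other dimensions and the Euler characteristic, so that
\[ B(Z) \leq |\chi_c(Z,\cK)| + 2B(Z'). \]
Repeat this at most $d$ times, until the subspace is a point, and apply Lemma~\ref{euler} at each step.
\end{proof}

\section{Additive twists over function fields}\label{sec:main}

Let $\pi$ be a cuspidal automorphic representation of ${\rm GL}_n$ over $\Fq(t)$, $n \geq 1$, with central character of finite order. Fix an isomorphism $\Ql \cong \mathbb{C}$. By L.~Lafforgue \cite{La2002}, $\pi$ corresponds to a lisse sheaf $F$ of rank $n$, pure of weight $0$, on an open subset of $\mathbb{P}^1$, and their local $L$-factors agree at every place. We call $\pi$ \emph{tame} or \emph{geometrically irreducible} when $F$ has that property. For example, when $p \geq 5$ both properties hold for all symmetric powers of a non-isotrivial elliptic curve. They also hold for the trivial character of ${\rm GL}_1$.

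Let $L(s,\pi)$ denote the product of the local factors at the places other than $\infty$. With $m$ monic and $|m| = q^{\deg m}$, define
\[ L(s,\pi) = \sum_m \frac{\lambda_\pi(m)}{|m|^s}, \qquad \frac{1}{L(s,\pi)} = \sum_m \frac{\mu_\pi(m)}{|m|^s}, \]
and let
\[ \Lambda_\pi(m) = \sum_{ab=m} \deg(a) \, \lambda_\pi(a) \, \mu_\pi(b) \]
be the coefficients of $-(\log q)^{-1} L'/L$. For the trivial character, $\mu_\pi$ and $\Lambda_\pi$ are the M\"obius function $\mu$ and the von Mangoldt function $\Lambda$.

\subsection{Main theorem}

\begin{theorem}\label{main}
For each $n \geq 1$ there is an effective constant $C$ with the following property. Let $p > d \geq 1$, let $q$ be a power of $p$, and let $\pi$ be tame and geometrically irreducible, with conductor of degree $c$ away from $\infty$. Let $f$ be one of the following functions:
\begin{enumerate}
   \item[(i)] $\lambda_\pi$, with $n \geq 2$;
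   \item[(ii)] $\mu_\pi$, with $n \geq 1$;
   \item[(iii)] $\Lambda_\pi$, with $n \geq 2$.
\end{enumerate}
Then, for every $\alpha \in \Fq(\!(1/t)\!)$,
\[ \Big| \sum_{m \in \cM_d(\Fq)} f(m) \, e(\alpha m) \Big| \leq C^{d+c} \, q^{(d+3)/2}. \]
\end{theorem}

\begin{corollary}\label{cor}
Keep the hypotheses of the theorem, and let $X = q^d$.
\begin{enumerate}
   \item[(i)] For each $\varepsilon > 0$ there is a $d_0 = d_0(n,\varepsilon)$ such that, if $d \geq d_0$, the sum has absolute value at most $X^{1/2}(Xq^c)^{\varepsilon}$.
   \item[(ii)] For every affine subspace $Z \subset \cM_d(\Fq)$,
   \[ \Big| \sum_{m \in Z} f(m) \Big| \leq C^{d+c} \, q^{(d+3)/2}. \]
\end{enumerate}
\end{corollary}
\begin{proof}
If $d \geq \max(C^{2/\varepsilon},3/\varepsilon)$, then $C \leq q^{\varepsilon/2}$ because $q>d$, and $q^{3/2} \leq X^{\varepsilon/2}$. This gives (i). Every linear form on polynomials of degree at most $d$ is the coefficient of $1/t$ in $\alpha m$ for some $\alpha$. Hence the indicator function of $Z$ is an average of functions $e(\alpha(m-m_0))$, with $m_0 \in Z$ fixed, which gives (ii).
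\end{proof}

\begin{remark}
Part (ii) shows that, for large $d$, the function $\mu$ has cancellation on every affine subspace of dimension at least $(1/2+\varepsilon)d$. The constant $1/2$ is optimal. Let $d \geq 4$ be even. The monic polynomials $a(t^2)$ of degree $d$ with $a(0)=1$ form an affine subspace of dimension $d/2-1$. The squarefree ones have discriminants in a single square class, so by Pellet's formula they all have the same value of $\mu$.
\end{remark}

\subsection{Proof of Theorem~\ref{main}}
Let $N$ consist of $\infty$ and the ramified points. The local monodromy of $F$ is quasi-unipotent by Grothendieck's theorem, so \S~\ref{ss:sheaves} applies. By tameness, the number $c$ defined there is the degree of the conductor away from $\infty$.

The sheaf $\cK$ of \eqref{sigma} is defined over $\Fq$ and is mixed of weights at most $0$. The trace functions of $\cF_1$ and $\cF_{\rm sgn}$ on $\cM_d(\Fq)$ are $\lambda_\pi$ and $(-1)^d \mu_\pi$, and induction of representations corresponds to Dirichlet convolution. So the trace function of $\cK$ is $(-1)^{d-h} f_h$, where
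\[ f_h(m) = \sum_{\substack{ab=m \\ \deg a = h}} \lambda_\pi(a) \, \mu_\pi(b). \]
On $\cM_d(\Fq)$ we have $\lambda_\pi = f_d$, $\mu_\pi = f_0$ and $\Lambda_\pi = \sum_h h f_h$. It therefore suffices to treat $f_h$, with $h=0$ if $n=1$.

Let $\xi_\alpha(m)$ be the coefficient of $1/t$ in $\alpha m$. For $y \in \Fq$, let $Z_y \subset \cM_d$ be defined by $\xi_\alpha(m) = y$. Then
\begin{equation}\label{fibres}
   \sum_{m \in \cM_d(\Fq)} f_h(m) \, e(\alpha m) = \sum_{y \in \Fq} \psi(y) \sum_{m \in Z_y(\Fq)} f_h(m).
\end{equation}
A non-empty $Z_y$ is either $\cM_d$, or the intersection of $\cM_d$ with a hyperplane $H \subset P_d$. Since $\cK$ vanishes outside $\cM_d$, the group $H_c^i(Z_y,\cK)$ equals $H^i(P_d,\cK)$ or $H^i(H,\cK)$, respectively. It vanishes for $i>d+1$, by Lemma~\ref{kunneth} and Theorem~\ref{vanishing}.

By Deligne's theorem \cite[3.3.1]{De1980}, the eigenvalues of Frobenius on $H^i_c(Z_y,\cK)$ have absolute value at most $q^{i/2}$. The trace formula and Proposition~\ref{betti} now give
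\[ \Big| \sum_{m \in Z_y(\Fq)} f_h(m) \Big| \leq C^{d+c} \, q^{(d+1)/2}. \]
Summing over the $q$ values of $y$ in \eqref{fibres} completes the proof. \qed

\subsection{Exponential sums over primes}\label{ss:primes}
The function $\Lambda$ is not covered by Theorem~\ref{main}, as its twists have main terms. We do not reach the exponent $1/2$ for it, but the bound for $\mu$ gives $2/3$.

Let $\xi'$ be the restriction of $\xi_\alpha$ to $V_{d-1}$. Choose an effective divisor $G$ over $\Fq$ that kills $\xi'$ and has least degree $\gamma$; if $\xi'=0$, this means $G=0$. A section of degree $\gamma$ has $\gamma+1$ coefficients and must satisfy $d-\gamma$ linear conditions, so $\gamma \leq (d+1)/2$. If $\infty \in \supp G$, put $\mathfrak{M}(\alpha) = 0$. Otherwise $G$ is the divisor of zeros of a monic polynomial $g$, and we define the major arc term
\[ \mathfrak{M}(\alpha) = e(\alpha g t^{d-\gamma}) \, \frac{\mu(g)}{\phi(g)} \, q^d, \]
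where $\phi$ is Euler's function.

\begin{theorem}\label{primes}
There is an absolute constant $C$ such that, for $p > d \geq 2$ and every $\alpha$,
\[ \Big| \sum_{m \in \cM_d(\Fq)} \Lambda(m) \, e(\alpha m) - \mathfrak{M}(\alpha) \Big| \leq C^d \, q^{2d/3+1}. \]
\end{theorem}
\begin{proof}
The sum equals $\sum_{i=0}^{d} (d-i) T_i$, where
\[ T_i = \sum_{a \in \cM_i(\Fq)} \mu(a) \sum_{b \in \cM_{d-i}(\Fq)} e(\alpha ab). \]
The term $i=d$ has coefficient zero. For $i<d$, the inner sum vanishes unless $\xi'(aV_{d-1-i}) = 0$, that is, unless the divisor of zeros of $a$ kills $\xi'$.

Suppose that $d - \gamma < i < d$. Then $d-1-i < \gamma$, so the pairing $\xi'(ab)$ on $V_i \times V_{d-1-i}$ has no kernel on the right. Its left kernel has dimension $2i+1-d$, and contains at most $q^{2i-d}$ monic polynomials of degree $i$. Hence $|T_i| \leq q^i$. On the other hand, Theorem~\ref{main} applied to the sum over $a$ gives $|T_i| \leq C^d q^{d - i/2 + 3/2}$. Raising these bounds to the powers $1/3$ and $2/3$ and multiplying, we find
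\[ |T_i| \leq C^d \, q^{2d/3+1}. \]

Now suppose that $i \leq d - \gamma$ and $i<d$. By Lemma~\ref{gcd} in degree $d-1$, a divisor of degree $i$ kills $\xi'$ if and only if it is at least $G$. If $\infty \in \supp G$, then $T_i = 0$ and we are done. Otherwise only the multiples of $g$ contribute, and
\[ T_i = e(\alpha g t^{d-\gamma}) \, \mu(g) \, q^{d-i} A_{i-\gamma}, \]
where
\[ A(u) = \sum_{l \geq 0} A_l u^l = (1-qu) \prod_{P \mid g} (1-u^{\deg P})^{-1} \]
is the generating series of $\mu$ on polynomials prime to $g$. Since $A(1/q) = 0$,
\[ \sum_{l \geq 0} (d-\gamma-l) A_l \, q^{d-\gamma-l} = -q^{d-\gamma-1} A'(1/q) = \frac{q^d}{\phi(g)}. \]
We have $|A_l| \leq 2^{\gamma+l} q$ and $q \geq 3$. Hence the terms with $l > d - 2\gamma$ contribute at most $C^d q^\gamma \leq C^d q^{(d+1)/2}$ to this series. The sum of $(d-i)T_i$ over $i \leq d-\gamma$ therefore differs from $\mathfrak{M}(\alpha)$ by at most this amount, and the theorem follows.
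\end{proof}

\begin{thebibliography}{99}

\bibitem{BaHa1991} R. C. Baker and G. Harman, \emph{Exponential sums formed with the M\"obius function}, J. London Math. Soc. (2) \textbf{43} (1991), 193--198.

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BiLe2019} P.-Y. Bienvenu and T. H. L\^e, \emph{Linear and quadratic uniformity of the M\"obius function over $\mathbb{F}_q[t]$}, Mathematika \textbf{65} (2019), 505--529.

\bibitem{Bo1978} E. Bombieri, \emph{On exponential sums in finite fields, II}, Invent. Math. \textbf{47} (1978), 29--39.

\bibitem{De1980} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math. IH\'ES \textbf{52} (1980), 137--252.

\bibitem{Dr1983} V. G. Drinfeld, \emph{Two-dimensional $\ell$-adic representations of the fundamental group of a curve over a finite field and automorphic forms on ${\rm GL}(2)$}, Amer. J. Math. \textbf{105} (1983), 85--114.

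\bibitem{Ha1966} D. R. Hayes, \emph{The expression of a polynomial as a sum of three irreducibles}, Acta Arith. \textbf{11} (1966), 461--488.

\bibitem{Ho1991} C. Hooley, \emph{On the number of points on a complete intersection over a finite field}, with an appendix by N. M. Katz, J. Number Theory \textbf{38} (1991), 338--358.

\bibitem{Il1981} L. Illusie, \emph{Th\'eorie de Brauer et caract\'eristique d'Euler-Poincar\'e (d'apr\`es P. Deligne)}, Ast\'erisque \textbf{82--83} (1981), 161--172.

\bibitem{Ka1993} N. M. Katz, \emph{Affine cohomological transforms, perversity, and monodromy}, J. Amer. Math. Soc. \textbf{6} (1993), 149--222.

\bibitem{Ka2001} N. M. Katz, \emph{Sums of Betti numbers in arbitrary characteristic}, Finite Fields Appl. \textbf{7} (2001), 29--44.

\bibitem{La2002} L. Lafforgue, \emph{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. \textbf{147} (2002), 1--241.

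\bibitem{La1987} G. Laumon, \emph{Correspondance de Langlands g\'eom\'etrique pour les corps de fonctions}, Duke Math. J. \textbf{54} (1987), 309--359.

\bibitem{Mi2006} S. D. Miller, \emph{Cancellation in additively twisted sums on ${\rm GL}(n)$}, Amer. J. Math. \textbf{128} (2006), 699--729.

\bibitem{Po2018} S. Porritt, \emph{A note on exponential-M\"obius sums over $\mathbb{F}_q[t]$}, Finite Fields Appl. \textbf{51} (2018), 298--305.

\bibitem{Sa1} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over short intervals in function fields}, arXiv:1809.05137.

\bibitem{Sa2} W. Sawin, \emph{A geometric approach to the sup-norm problem for automorphic forms: the case of newforms on ${\rm GL}_2(\mathbb{F}_q(T))$ with squarefree level}, arXiv:1907.08098.

\bibitem{Sa3} W. Sawin, \emph{Square-root cancellation for sums of factorization functions over squarefree progressions in $\mathbb{F}_q[t]$}, arXiv:2102.09730.

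\bibitem{Wi1929} J. R. Wilton, \emph{A note on Ramanujan's arithmetical function $\tau(n)$}, Proc. Cambridge Philos. Soc. \textbf{25} (1929), 121--129.

\end{thebibliography}

\end{document}
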